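\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bk}{\mathbf k}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rH}{\mathrm H}
\newcommand{\VB}{\mathrm{VB}}
\newcommand{\inv}{\mathrm{inv}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
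\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}

\title[Stability in every codimension]{Rational stability in every codimension for the cohomology of congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rational cohomology of the principal congruence subgroups of $\SL_n(\Z)$ is representation stable in every fixed codimension. For prime level we bound all higher syzygies, which proves a conjecture of Miller--Nagpal--Patzt in characteristic zero. For arbitrary level, we show that the codimension $j$ cohomology is generated in ranks at most $8j$. We also show that the integral codimension-one cohomology at level three is generated in rank two, which is optimal. The main tools are a finiteness theorem for Hopf monoids of representations of finite general linear groups, and Franke's description of automorphic forms.
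\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Miller--Nagpal--Patzt \cite{MNP} proved a representation stability theorem for congruence subgroups of level three, one degree below their cohomological dimension. In this paper we remove the restrictions on the level and on the degree when the coefficients have characteristic zero. In the case they treated, we find the optimal integral statement.

\subsection{Cohomology of congruence subgroups}
Let $\Gamma_n(N)$ and $\GL_n^\pm(\Z/N)$ be the kernel and the image of $\GL_n(\Z)\to\GL_n(\Z/N)$. Let $\St_n$ be the Steinberg module of $\Q^n$, and let $\bk$ be a commutative ring. For $N\ge3$, the group $\Gamma_n(N)$ is a torsion-free subgroup of $\SL_n(\Z)$, and Borel--Serre duality \cite{BS} gives
\[
\rH^{\binom n2-j}(\Gamma_n(N);\bk)\cong \rH_j(\Gamma_n(N);\St_n\otimes\bk).
\]
We call $j$ the {\bf codimension}. As $n$ varies, the groups on the right form a module $\rH_j(\Gamma(N);\St)$ over the apartment monoid $\bA_{\Gamma(N)}$ of \cite{MNP}. This monoid is the exterior algebra on the trivial representation in rank one, and it acts by adding vectors to apartment classes. The module has {\bf generation degree} $\le d$ if its $\Tor_0$ vanishes in ranks above $d$. Equivalently,
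\[
\Ind_{\GL^\pm_{n-1}(\Z/N)}^{\GL^\pm_n(\Z/N)}\rH^{\binom{n-1}2-j}(\Gamma_{n-1}(N);\bk)\longrightarrow \rH^{\binom n2-j}(\Gamma_n(N);\bk)
\]
is onto for all $n>d$.

The main theorem of \cite{MNP} says that the generation degree is at most $4$ when $N=3$ and $j=1$. Refining a question of Church--Farb--Putman, \cite[Conjecture 6.1]{MNP} predicts that every $\Tor_i$ is supported in finitely many ranks, for every prime level and every codimension. Our main result proves this in characteristic zero.

\begin{theorem}\label{thm:main}
Let $\bk$ be a field of characteristic zero and let $p$ be a prime. For all $i,j\ge0$,
\[
\Tor_i^{\bA_{\Gamma(p)}}\bigl(\bk,\rH_j(\Gamma(p);\St)\bigr)
\]
is supported in finitely many ranks.
\end{theorem}

For $i=0$ we can allow any level, and we get a linear bound that does not depend on the level.

\begin{theorem}\label{thm:gen}
For all $N\ge3$ and $j\ge0$, the sequence $\{\rH^{\binom n2-j}(\Gamma_n(N);\Q)\}_{n\ge0}$ has generation degree $\le 8j$.
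\end{theorem}

A separate and elementary argument sharpens the main theorem of \cite{MNP} for arbitrary coefficients.

\begin{theorem}\label{thm:three}
For every nonzero commutative ring $\bk$, the sequence $\{\rH^{\binom n2-1}(\Gamma_n(3);\bk)\}_{n\ge0}$ has generation degree exactly $2$. It is generated by the class $1\in\rH^0(\Gamma_2(3);\bk)$. In particular, $\rH^{\binom n2-1}(\Gamma_n(3);\bk)$ is a cyclic $\bk[\GL_n(\F_3)]$-module.
\end{theorem}

The cases of the conjecture proved in \cite{MNP} are $j=0$ with $i\le1$, $j=0$ with $p=3$, and $(i,j,p)=(0,1,3)$. Later work on congruence subgroups has mostly concerned codimension at most two. Miller--Patzt--Putman \cite{MPP} studied the top cohomology, and Br\"uck--Miller--Patzt--Sroka--Wilson \cite{BMPSW} gave lower bounds in codimension one. Scalamandre \cite{Sc2} computed multiplicities of the Steinberg representation in codimensions zero and one. Abdelnaim--Miller \cite{AM} treated Hecke congruence subgroups in codimensions one and two. We know of no earlier finite generation theorem for $\Gamma_n(N)$ in a codimension $j\ge2$.

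The natural way to extend the method of \cite{MNP} would be to show that the Steinberg monoid of $\Z$ is Koszul. This is open, and the analogous statement fails for several other Euclidean rings \cite{BMP}. We do not use it. We do use Deng's recent proof of the Church--Farb--Putman conjecture.

\begin{theorem}[{Deng \cite[Theorem 1.1]{De}}]\label{thm:deng}
$\rH^{\binom n2-j}(\SL_n(\Z);\Q)=0$ for $n\ge j+2$.
\end{theorem}

This enters only in \S\ref{sec:proofs}. For $j\le2$ the earlier results of \cite{CP,BMPSW} can be used in its place.

\begin{remark}
We do not prove the conjecture with integer coefficients. Theorem~\ref{thm:main} shows only that the integral $\Tor$ groups are finite in large rank. We also do not claim that the constant $8$ in Theorem~\ref{thm:gen} is optimal.
\end{remark}

\subsection{Finiteness properties of Hopf monoids}
Besides their product, Steinberg modules have a coproduct given by parabolic restriction. At level one, the two make Steinberg homology into a Hopf algebra \cite{AMP,BCGP}. Ash--Miller--Patzt observed that the Steinberg modules themselves form a bialgebra with respect to two different tensor products, and they proposed applying this to congruence subgroups \cite[Remark 1.4]{AMP}; see also \cite[\S2]{KRS}. We call such an object a {\bf Hopf monoid}. The definition is in \S\ref{sec:hopf}.

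The Steinberg homology of level $N$ is a Hopf monoid $\cH=\bigoplus_j\cH_j$ of representations of the groups $\GL_n(\Z/N)$. For a sequence $X$ of such representations, write $X=X^{\inv}\oplus X^\natural$, where $X^\inv$ consists of the $\SL_n$-invariants. Call $X$ {\bf bounded} if it vanishes for large $n$. Theorem~\ref{thm:main} follows from an algebraic statement and an automorphic one.

\begin{theorem}\label{thm:alg}
Let $H=\bigoplus_{j\ge0}H_j$ be a Hopf monoid of complex representations of the groups $\GL_n(\F_p)$. Assume the following.
\begin{enumerate}
\item The rank one part $H_0(1)$ has odd parity and is a sum of distinct characters $\chi$ with $\chi(-1)=1$. The map $A=\Sym H_0(1)\to H_0$ is onto.
\item For each $j$, both $H_j^\inv$ and $\Prim(H)_j^\natural$ are bounded.
\end{enumerate}
Then $\Tor_i^A(\C,H_j)$ is bounded for all $i$ and $j$.
\end{theorem}

\begin{theorem}\label{thm:prim}
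For every level $N\ge2$, the primitives $\Prim(\cH)_j^\natural$ vanish in ranks $n>4j+4$.
\end{theorem}

The proof of Theorem~\ref{thm:alg} borrows two positivity arguments. One was developed for deformed Fock spaces by Bo\.zejko--Speicher \cite{BoSp} and J\o rgensen--Proskurin--Samo\u\i lenko \cite{JPS}. The other is a variant of Garland's method \cite{Ga}. The proof of Theorem~\ref{thm:prim} rests on Franke's work \cite{Fr}. Like Deng, we split a cuspidal support into blocks by means of constant terms and estimate each block. Deng's estimates use the scarcity of cusp forms of level one, which is not available here.

\subsection*{Outline of the paper}
In \S\ref{sec:hopf} we show that every Hopf monoid degenerates to an explicit model. In \S\ref{sec:finite} we bound the syzygies of the model and prove Theorem~\ref{thm:alg}. In \S\ref{sec:aut} we prove Theorem~\ref{thm:prim} and deduce Theorems~\ref{thm:main} and~\ref{thm:gen}. Theorem~\ref{thm:three} is proved in \S\ref{sec:three}, which can be read on its own.

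\section{Hopf monoids}\label{sec:hopf}

This section sets up the algebra. Fix $N\ge2$ and put $R=\Z/N$. Until \S\ref{sec:three}, the coefficients are $\C$.

\subsection{Two tensor products}
A {\bf $\VB$-module} is a functor from the groupoid of finite-rank free $R$-modules to finite-dimensional super vector spaces. The Koszul sign rule is always in force. A $\VB$-module $X$ may carry a further grading $X=\bigoplus_{j\ge0}X_j$ by {\bf weight}, which creates no signs. A summand of $V$ means a free submodule with free quotient. Put
\[
(X\otimes Y)(V)=\bigoplus_{V=W\oplus W'}X(W)\otimes Y(W'),\qquad
(X\circ Y)(V)=\bigoplus_{W\subset V}X(W)\otimes Y(V/W),
\]
where $W$ and $W'$ are summands. Both products are exact and associative, and $\otimes$ is symmetric. There is a natural surjection $X\otimes Y\to X\circ Y$. Taking the direct sum of two pairs $W\subset V$ gives a map
\begin{equation}\label{eq:interchange}
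(X\circ Y)\otimes(X'\circ Y')\to(X\otimes X')\circ(Y\otimes Y').
\end{equation}
Hence a $\circ$-product of $\otimes$-monoids is a $\otimes$-monoid.

A {\bf Hopf monoid} is a commutative $\otimes$-monoid $H$ with $H(0)=\C$, together with a coassociative and counital map of monoids $\Delta\colon H\to H\circ H$. All structure maps preserve weights. Let $H_+$ be the part of positive rank. The {\bf cobar complex} of $H$ is $H_+\to H_+\circ H_+\to\cdots$, and $\Prim(H)$ is the kernel of its first map. If $X$ and $Y$ are $H$-modules, then so is $X\circ Y$, by $\Delta$ and \eqref{eq:interchange}.

For a character $\chi$ of $R^\times$, let $X^\chi$ be the graded vector space of multiplicities of $\chi(\det)$ in the representations $X(R^n)$. By Frobenius reciprocity, $X\mapsto X^\chi$ turns both products into the ordinary tensor product, with the symmetry multiplied by $\chi(-1)^{ab}$ in ranks $(a,b)$. Thus $H^\chi$ is an ordinary graded Hopf algebra for this sign rule.

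We give all $\VB$-modules invariant inner products. The space $(X_1\otimes\dots\otimes X_k)(V)$ is an orthogonal sum over splittings $V=D_1\oplus\dots\oplus D_k$. A group of block unitriangular maps, such as $\Hom(D_a,D_b)$, carries a splitting to other splittings, and averaging over it is an orthogonal projection. Indeed, for fixed ranks the space is induced from a Levi subgroup, and we are averaging on the right over a group that the Levi normalizes. Let $e$ be the average over all splittings with the same flag $D_1\subset D_1\oplus D_2\subset\cdots$. We identify $X_1\circ\dots\circ X_k$ with the image of $e$.

If $D_1$ and $D_2$ are nonzero, then $\Hom(D_1,D_2)$ and $\Hom(D_2,D_1)$ generate $\SL(D_1\oplus D_2)$. So if $X(0)=Y(0)=0$, then
\begin{equation}\label{eq:both}
\text{the vectors of $X\otimes Y$ fixed by both averages form $(X\otimes Y)^\inv$.}
\end{equation}

\subsection{A model Hopf monoid}
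Let $P$ be a $\VB$-module with $P(0)=0$, and put $T(P)=\bigoplus_kP^{\circ k}$. It is spanned by {\bf words}, that is, flags with a {\bf letter} from $P$ on each step. The shuffle product and deconcatenation make $T(P)$ a Hopf monoid.

Let $P[-1]$ be $P$ placed in homological degree $-1$. Let $\cR=\cR(P)$ be the quotient of $\Sym(P[-1])$ by the ideal $\bigoplus_{k\ge2}(\Sym^kP[-1])^\natural$. Thus
\begin{equation}\label{eq:R}
\cR_+=P^\natural[-1]\oplus\bigoplus_\chi\Lambda^\chi_+\otimes\chi(\det),\qquad \Lambda^\chi=\Sym(P^\chi[-1]),
\end{equation}
and the only nonzero products in $\cR_+$ are those within one $\Lambda^\chi$. The product factors through $\cR\circ\cR$, so we can form the bar complex $\BAR(\cR)=T(\cR_+[1])$ with respect to $\circ$. Since $\cR$ is commutative, the bar differential is a derivation of the shuffle product. The complex lies in degrees $\le0$, and its degree zero part is $T(P)$. Define the Hopf monoid
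\[
B(P)=\rH_0(\BAR(\cR))\subset T(P).
\]
Its length $k$ part is $\bigcap_{a<k}\ker m_a$. Here the {\bf merge} $m_a$ applies to letters $a$ and $a+1$ the projection of $P\circ P$ onto the antisymmetric part of $(P\circ P)^\inv=(P\otimes P)^\inv$.

\begin{proposition}\label{prop:model}
\leavevmode
\begin{enumerate}
\item The inclusion $B(P)\to\BAR(\cR)$ is a quasi-isomorphism.
\item The monoid $B(P)$ is generated by $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Break each bar word into maximal strings with the same $\chi$. This writes $\BAR(\cR)$ as a sum of $\circ$-products of copies of $P^\natural$ and of reduced bar complexes of the algebras $\Lambda^\chi\otimes\chi(\det)$. It suffices to treat one of the latter. Up to the twist by $\chi(\det)$, its rank $n$ part is
\[
\bigoplus_{c\subset\{1,\dots,n-1\}}\C[\Fl_c]\otimes\Lambda^\chi_{n_1}\otimes\dots\otimes\Lambda^\chi_{n_s}.
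\]
Here $\Fl_c$ is the set of flags of type $c$ in $R^n$, and $n_1,\dots,n_s$ are the ranks of their steps.

The complex of flags in $R^n$ is $(n-2)$-spherical by the Solomon--Tits theorem; see \cite[Theorem A]{Sc1} for composite $N$. Its links are joins of smaller such complexes, so it is Cohen--Macaulay. Therefore each type-selected subcomplex has reduced homology only in its top degree. Let $Z_c$ be this homology for type $c$. We claim that there are decompositions $\C[\Fl_c]\cong\bigoplus_{b\subset c}Z_b$ under which the forgetful maps are the projections. Suppose they are given for the proper subsets of $c$. Then the cycles of next-to-top degree in the subcomplex of type $c$ are $\bigoplus_{b\subsetneq c}Z_b$. The space $\C[\Fl_c]$ maps onto them with kernel $Z_c$, and we choose a splitting.

Our complex is therefore a sum over $b$ of $Z_b$ tensored with ordinary bar complexes of $\Lambda^\chi$, one for each step of $b$. These have homology only in degree zero, because a free graded-commutative algebra is Koszul.

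(b) We adapt the argument of \cite{JPS}. For $w$ in the symmetric group $\mathfrak S_k$, let $T_w=ewe$. This is a contraction of $P^{\circ k}(V)$ with adjoint $T_{w^{-1}}$. Let $U$ be the group defining $e$. If $\ell(ww')=\ell(w)+\ell(w')$, then $U=(U\cap w^{-1}Uw)(U\cap w'Uw'^{-1})$, and so $T_wT_{w'}=T_{ww'}$. Write $T_a$ for the operator of the $a$th simple reflection. By \eqref{eq:both}, the $(-1)$-eigenspace of $T_1$ on $P\circ P$ consists of the antisymmetric invariants. Hence the length $k$ part of $B(P)(V)$ is
\[
B^k=\bigcap_a\im(1+T_a).
\]

The self-adjoint operator $\Theta=\sum_wT_w$ takes values in the span of the shuffle products of $k$ letters, which lies in $B^k$. It is enough to show that $\Theta$ is injective on $B^k$. We use induction on $k$.

For $J\subset\{1,\dots,k-1\}$ write $\Theta=\Theta_J\Phi_J$. Here $\Theta_J$ is the sum over the parabolic subgroup $\mathfrak S_J$, and $\Phi_J$ is the sum over the minimal representatives of $\mathfrak S_J\backslash\mathfrak S_k$. Inclusion--exclusion gives $\sum_J(-1)^{|J|}\Phi_J=T_{w_0}$, where $w_0$ is the longest element.

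Let $x\in B^k$ satisfy $\Theta x=0$. If $J$ is proper, then $x\in\im\Theta_J$ by induction and $\Phi_Jx\in\ker\Theta_J$, so $\langle\Phi_Jx,x\rangle=0$. Thus $\langle T_{w_0}x,x\rangle=\pm\|x\|^2$. A reduced word for $w_0$ can end in any simple reflection, so $\|T_ax\|=\|x\|$ for all $a$. Since $x$ is orthogonal to $\ker(1+T_a)$, this forces $T_ax=x$. Then $0=\Theta x=k!\,x$.
\end{proof}

\subsection{Degeneration to the model}

\begin{theorem}\label{thm:degenerate}
Let $H$ be a Hopf monoid. Let $H'$ be its associated graded for the powers of the ideal $H_+$, and put $P=\Prim(H')$.
\begin{enumerate}
\item The associated graded of $H'$ for the coradical filtration is $B(P)$.
\item The $\natural$-part of the cobar complex of $H$ is exact except at its first term, and $P^\natural\cong\Prim(H)^\natural$.
\end{enumerate}
\end{theorem}

\begin{proof}
The coradical filtration consists of the kernels of the iterated reduced coproducts. As for ordinary Hopf algebras, these coproducts embed its associated graded $H''$ in $T(P)$ as a Hopf submonoid containing $P$. By Proposition~\ref{prop:model}(b), $H''$ contains $B(P)$.

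The monoid $H'$ is generated by $H_+/H_+^2$, which is primitive. Hence each ordinary Hopf algebra $H'^\chi$ is primitively generated, and therefore cocommutative. This says that the merge kills the length two part of $H''$. Since $H''$ is closed under deconcatenation, every merge kills $H''$. This proves (a).

By Proposition~\ref{prop:model}(a) and bar--cobar duality, the cobar complex of $B(P)$ has cohomology $\cR_+$, with the products of $k$ letters in the $k$th term. Its $\natural$-part is $P^\natural$, in the first term. Both filtrations are finite in each rank, so their spectral sequences give (b).
\end{proof}

\section{Finiteness properties of Hopf monoids}\label{sec:finite}

In this section $N=p$ is prime, and we prove Theorem~\ref{thm:alg}. Let $H$ satisfy its hypotheses, and let $P$ be as in Theorem~\ref{thm:degenerate}. Then each $P_j$ is bounded. Each $A^\chi$ is an exterior algebra on at most one generator, so $P_0^\inv=H_0(1)$. Consequently
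\begin{equation}\label{eq:noinv}
(\Sym^kP_0)^\inv=0\qquad\text{for }k\ge2.
\end{equation}
Put $S=\Sym P_0$, a Hopf monoid in which $P_0$ is primitive, and put $B=B(P_0)$. For an $S$-module or a complex of $S$-modules $M$, write $\Tor_i(M)=\Tor_i^S(\C,M)$. This is the homology of the Koszul complex $\Sym(P_0[1])\otimes M$. We say that $M$ has {\bf finite type} if each $\Tor_i(M)$ is bounded.

\subsection{Parabolic products of modules}
We will also need {\bf marked} $\VB$-modules. These are functors on pairs $(V,F)$, where $F\colon V\to\F_p$ is a nonzero linear map. Let $M$ be marked, and let $X$ and $Y$ be unmarked. In $X\otimes M$ we require the summand carrying $X$ to lie in $\ker F$. We put
\[
(X\circ M\circ Y)(V,F)=\bigoplus X(W_1)\otimes M(W_2/W_1,F)\otimes Y(V/W_2),
\]
summed over $W_1\subset W_2$ with $F|_{W_1}=0$ and $F|_{W_2}\ne0$. If $X$ and $Y$ are $S$-modules, then $S$ acts on $X\circ M\circ Y$ through its coproduct and the two outer factors. The same holds when $M$ is unmarked.

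\begin{lemma}\label{lem:garland}
Let $M$ be a bounded $\VB$-module, marked or not. If $X$ and $Y$ are $S$-modules of finite type, then $X\circ M\circ Y$ has finite type.
\end{lemma}

\begin{proof}
Using minimal free resolutions, we may assume that $X=S\otimes X'$ and $Y=S\otimes Y'$ with $X'$ and $Y'$ bounded. The Koszul complex is then graded by the total number $k$ of letters from $P_0$. It is enough to show that its $i$th homology vanishes for large $k$. In the unmarked case, read $F=0$ below.

Let $\cE=(P_0^{\otimes k}\otimes X'\otimes Y'\otimes M)(V,F)$. This is a sum over splittings
\[
V=D_1\oplus\dots\oplus D_k\oplus V_X\oplus V_Y\oplus V_M.
\]
For $J\subset[k]$, put $D_J=\bigoplus_{a\in J}D_a$ and $Z_J=D_J\oplus V_X\oplus(V_M\cap\ker F)$. Let $f_J$ be the average over the group generated by $\Hom(V_M,D_J\oplus V_X)$ and $\Hom(V_Y,Z_J)$. For $a\notin J$, let $e_{a,J}$ be the average over $\Hom(D_a,Z_J)$. For fixed $J$ these projections commute. Moreover,
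\begin{equation}\label{eq:unions}
f_Jf_{J'}=f_{J\cup J'},\qquad e_{a,J}e_{a,J'}=e_{a,J\cup J'}.
\end{equation}

Our complex consists of the $\mathfrak S_k$-invariants in a complex with one term for each partition $[k]=I\sqcup J\sqcup J'$ into Koszul letters, letters of $X$, and letters of $Y$. This term is the image of $f_J\prod_{a\in J'}e_{a,J}$, placed in degree $|I|$. The differential moves a letter from $I$ to $J$ or to $J'$, and projects.

Filter by $|J|$. What remains of the differential is a cube of the commuting projections $e_{a,J}$, whose homology is their common kernel. So the complex is quasi-isomorphic to its subcomplex $\bigoplus_Ip_I\cE$, where
\[
p_I=f_J\,q_{I,J},\qquad q_{I,J}=\prod_{a\in I}(1-e_{a,J}),\qquad J=[k]\setminus I.
\]
In this subcomplex, the differential $d$ and its adjoint $d^*$ are alternating sums of the projections $p_I$.

Suppose that $\xi=(\xi_I)_{|I|=i}$ is a nonzero $\mathfrak S_k$-invariant chain with $d\xi=d^*\xi=0$. Normalize it so that $\|\xi_I\|=1$ for all $I$. Fix $I$, with complement $J$. We make two estimates.

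First let $b\in I$. We have $e_{b,J}\xi_I=0$. By \eqref{eq:unions}, the vectors $e_{b,J-a}\xi_I$ for $a\in J$ are projections of $\xi_I$ onto mutually orthogonal subspaces. They have equal norms by symmetry, so each has squared norm at most $1/(k-i)$. Hence
\begin{equation}\label{eq:eps}
\|\xi_I-q_{I,J-a}\xi_I\|\le\varepsilon\coloneqq\sqrt{i/(k-i)}\qquad\text{for }a\in J.
\end{equation}
Second, by \eqref{eq:both} and \eqref{eq:noinv}, no nonzero symmetric vector of $P_0\otimes P_0$ is fixed by $e$. Since $P_0$ is bounded, there is a $\gamma>0$ with $\|(1-e)x\|\ge\gamma\|x\|$ for all symmetric $x$. The vector $\xi_I$ is symmetric in $a$ and any other letter of $J$, so $\|(1-e_{a,J-a})\xi_I\|\ge\gamma$. With \eqref{eq:eps}, this gives $\|p_{I+a}\xi_I\|\ge\gamma-\varepsilon$.

Now expand $\|d\xi\|^2+\|d^*\xi\|^2$. For $I'=I+a-b$, the ordered pair $(I,I')$ contributes two cross terms with opposite signs. By \eqref{eq:unions}, the one from $d$ is $\langle f_{J+b}\xi_I,\xi_{I'}\rangle=\langle\xi_I,\xi_{I'}\rangle$. The one from $d^*$ is
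\[
\langle p_{I+a}\xi_I,\xi_{I'}\rangle=\langle q_{I,J-a}\xi_I,\;q_{I',J-a}\xi_{I'}\rangle.
\]
By \eqref{eq:eps}, these differ by at most $2\varepsilon$. Once $\varepsilon<\gamma$, we obtain
\[
0=\|d\xi\|^2+\|d^*\xi\|^2\ge\sum_I\sum_{a\notin I}\bigl((\gamma-\varepsilon)^2-2i\varepsilon\bigr).
\]
The right side is positive for large $k$, a contradiction.
\end{proof}

\subsection{Weight zero}
Let $\Sigma X$ be the marked module $(V,F)\mapsto X(V)$. Cutting a word at the first letter on which $F$ is nonzero gives an injection of $B$-modules $\Sigma B\to B\circ\Sigma P_0\circ B$.

\begin{lemma}\label{lem:summand}
The $B$-module $\Sigma B$ is isomorphic to a direct summand of $B\circ\Sigma P_0\circ B$.
\end{lemma}

\begin{proof}
The letters have types $P_0^\natural$ and $\chi\subset P_0(1)$. A merge vanishes unless both letters have the same type $\chi$. So $\Sigma B$ splits according to the type of the marked letter, and the part of type $P_0^\natural$ is all of $B\circ\Sigma P_0^\natural\circ B$.

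Fix $\chi$ and put $E=B\circ\Sigma\chi\circ B$. A line on which $F$ is nonzero has exactly one complement in $\ker F$. Hence $X\otimes\Sigma\chi\cong\Sigma\chi\circ X$ for every $X$. This has two consequences.

First, the submodule $E_0$ generated by $\Sigma\chi$ maps isomorphically onto the quotient $\C\circ\Sigma\chi\circ B$ of $E$. So $E=E_0\oplus(B_+\circ\Sigma\chi\circ B)$.

Second, there is a unique map $\phi\colon\Sigma\chi\circ P_0\to P_0\circ\Sigma\chi$ such that $(\mathrm{id},\phi)$ kills the shuffle products of a letter with the marked letter. Define
\[
\partial\colon E\to B\circ(P_0\circ\Sigma\chi)\circ B
\]
as the sum of two maps. One detaches the last letter of the left word. The other detaches the first letter of the right word and applies $\phi$. The map $\partial$ commutes with multiplication by a letter, since the two terms that detach the new letter cancel. So $\partial$ is $B$-linear and kills $E_0$. It is injective on $B_+\circ\Sigma\chi\circ B$, as one sees from the terms with the shortest left word. Thus $\ker\partial=E_0$.

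Write $\partial=(\partial_1,\partial_2)$, according to whether the detached letter has type $\chi$ or not, and put $E_a=\ker\partial_a$. The merge also kills shuffle products, and it is injective on the one-dimensional space $\chi\circ\Sigma\chi$. So $\partial_1$ records exactly the merges that involve the marked letter. Hence $E_1$ is the part of $\Sigma B$ of type $\chi$.

We have $E_1\cap E_2=E_0$. Since $B_+$ splits according to the type of the last letter, $E_1+E_2$ contains $B\circ\Sigma\chi\circ\C$. The latter generates $E$, by induction on the rank of the right word. Therefore $E/E_0=E_1/E_0\oplus E_2/E_0$. As $E_0$ is a summand of $E$, the module $E_1\cong E_0\oplus E_1/E_0$ is isomorphic to a summand of $E$.
\end{proof}

\begin{proposition}\label{prop:zero}
The $S$-module $B$ has finite type.
\end{proposition}

\begin{proof}
Put $\cK_t=\Tor_t(B)$. We have $\cK_0=\C$ by Proposition~\ref{prop:model}(b). Let $i\ge1$, and assume that $\cK_t$ is bounded for $t<i$. For a marked $B$-module $M$, the action map from the free module $B\otimes M$ induces a map $\cK_i\otimes M\to\Tor_i(M)$. Let $C(M)$ be its cokernel. Let $U_F$ be the group of transvections $v\mapsto v+F(v)h$ with $h\in\ker F$.

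\emph{Step 1: $U_F$ acts trivially on $C(\Sigma B)(V,F)$ in large rank.}
By Lemma~\ref{lem:summand}, we may replace $\Sigma B$ by $M=B\circ\Sigma P_0\circ B$. Let $G\to B$ be the minimal free resolution, with $G_t=S\otimes\cK_t$. Then $G\circ\Sigma P_0\circ G$ resolves $M$. By Lemma~\ref{lem:garland}, the module $G_a\circ\Sigma P_0\circ G_b$ has finite type when $a,b<i$. So in large rank $\Tor_i(M)$ is a quotient of
\[
W=\Tor_0(G_i\circ\Sigma P_0\circ S)\oplus\Tor_0(S\circ\Sigma P_0\circ G_i).
\]
We describe a spanning set of $W$. Take a splitting $V=V'\oplus D$ with $D=D_0\oplus\dots\oplus D_k\subset\ker F$. Put a marked letter on $V'$, an element $z\in\cK_i(D_0)$ on $D_0$, and letters on $D_1,\dots,D_k$. Then place each $D_a$ on the left or on the right. The relations in $\Tor_0$ say that moving a letter to the other side only changes the sign.

Lift $\Delta\colon B\to B\circ B$ to an $S$-linear chain map $\delta\colon G\to G\circ G$. In $C(M)$ we also kill the products $\delta(z)m$, for $z\in\cK_i$ and $m\in S\circ\Sigma P_0\circ S$. Composing $\delta$ with the augmentation of either factor gives a lift of the identity of $B$. Hence the two extreme components of $\delta(z)$ are $z\circ1$ and $1\circ z$, up to terms in which the element of $\cK_i$ has smaller rank.

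Filter $C(M)$ by the rank of $D_0$. In the associated graded, $z$ too can be moved to the other side. Consider the class of a spanning element. With everything on the left, it is fixed by $\Hom(V',D)$. With everything on the right, it is fixed by $\Hom(D,V'\cap\ker F)$. The first group contains the transvections in $U_F$ with $h\in D$. Commutators of the two groups give those with $h\in V'\cap\ker F$. So the finite group $U_F$ acts trivially on the associated graded, and hence on $C(M)(V,F)$.

\emph{Step 2: $\cK_i$ is bounded.}
Choose any nonzero $F$ on $V$. Filter the Koszul complex of $B$ at $V$ by the number $a$ of Koszul letters on which $F$ is nonzero. The subcomplex with $a=0$ is the Koszul complex of $\Sigma B$. The other graded pieces are sums of Koszul complexes of $\Sigma B$ or of $B$ on complements of these $a$ letters, shifted by $a$. For $t<i$, the module $\Tor_t(\Sigma B)$ is bounded, by the resolution in Step 1. So in large rank the pieces with $a\ge1$ have no homology in degree $i$, and
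\[
\Tor_i(\Sigma B)(V,F)\to\cK_i(V)
\]
is onto. This map factors through $C(\Sigma B)$, because $B_+$ is generated by $P_0$ and so acts by zero on $\cK_i$.

The groups $U_F$ generate $\SL(V)$. By Step 1, $\cK_i=\cK_i^\inv$ in large rank. Finally, $\cK_i^\chi$ is a subquotient of $\Sym^i(P_0^\chi[1])\otimes B^\chi$, which is bounded by \eqref{eq:noinv}.
\end{proof}

\subsection{Positive weight}

\begin{proposition}\label{prop:positive}
For every $j$, the $S$-module $B(P)_j$ has finite type.
\end{proposition}

\begin{proof}
Let $\cR=\cR(P)$, so that $\cR_0=\cR(P_0)$. Call a graded $\cR_0$-module $M$ {\bf balanced} if the action factors through both $\cR_0\circ M$ and $M\circ\cR_0$. Such a module is a bimodule for $\circ$. The $\cR_j$ and their subquotients are balanced. Given balanced modules $M_1,\dots,M_r$, form the iterated two-sided bar complex
\[
\bB(M_1,\dots,M_r)=\BAR(\cR_0)\circ M_1\circ\BAR(\cR_0)\circ\dots\circ M_r\circ\BAR(\cR_0),
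\]
whose differential includes the actions on the $M_a$. Shuffling in letters of $P_0$ makes it a complex of $S$-modules. Indeed, the two terms of the differential that multiply a new letter into the same entry from opposite sides cancel. This construction has three properties.
\begin{itemize}
\item It is exact in each variable.
\item An entry $M_a=\cR_0$ can be deleted. Deconcatenation, with $1\in\cR_0$ in the middle, gives the required $S$-linear quasi-isomorphism.
\item If all $M_a$ are bounded and have trivial action, then it is quasi-isomorphic to $B\circ M_1\circ B\circ\dots\circ M_r\circ B$. This has finite type by Proposition~\ref{prop:zero} and Lemma~\ref{lem:garland}.
\end{itemize}
Let $\mathcal T$ be the smallest class of balanced modules that contains $\cR_0$ and the bounded modules with trivial action, and is closed under shifts, summands, and two-out-of-three in short exact sequences. Changing one variable at a time, we see that $\bB(M_1,\dots,M_r)$ has finite type whenever all $M_a$ lie in $\mathcal T$.

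Filtering by rank shows that $\mathcal T$ contains every bounded balanced module. Let $x_\chi\in\cR_0$ be the generator given by $\chi\subset P_0(1)$. Then $x_\chi\C[x_\chi]$ is a summand of $(\cR_0)_+$, so it lies in $\mathcal T$. So does $x_\chi^m\C[x_\chi]$ for each $m\ge1$. By \eqref{eq:R}, each $\cR_j$ with $j\ge1$ is the sum of a bounded module and finitely many shifts of such modules. Thus $\cR_j\in\mathcal T$.

Filter $\BAR(\cR)_j$ by the number of entries of positive weight. The associated graded is a finite sum of shifts of complexes $\bB(\cR_{j_1},\dots,\cR_{j_r})$. So $\BAR(\cR)_j$ has finite type. Proposition~\ref{prop:model}(a) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Lift $P_0\subset H'_0$ to $H_0$, compatibly with the filtration. This gives a map $S\to H_0$. The two filtrations in Theorem~\ref{thm:degenerate} induce filtrations of the Koszul complex, so Proposition~\ref{prop:positive} shows that $H_j$ has finite type over $S$.

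We have $S=A\otimes\Sym P_0^\natural$, and $A\to H_0$ is onto. After subtracting elements of $A$ from the generators $P_0^\natural$, we may assume that they map to zero. Then
\[
\Tor^S_*(\C,H_j)=\Sym(P_0^\natural[1])\otimes\Tor^A_*(\C,H_j),
\]
and so each $\Tor_i^A(\C,H_j)$ is bounded.
\end{proof}

\section{Primitive classes in the cohomology of congruence subgroups}\label{sec:aut}

We return to an arbitrary level $N\ge2$. We construct the Hopf monoid $\cH$ and then bound its primitives using automorphic forms.

\subsection{The Hopf monoid of Steinberg homology}
For a free $R$-module $V$ of rank $n$, put
\[
\cH_j(V)=\rH_j\bigl(\GL_n(\Z);\St_n\otimes\C[\Iso(R^n,V)]\bigr),
\]
with weight $j$ and parity $n+j$. This is the homology, with Steinberg coefficients, of the groupoid of lattices $X$ with an isomorphism $X/NX\cong V$. Concatenation of apartment classes makes $\cH$ a commutative monoid.

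Let $W$ be a summand of a lattice $X$. The map from the top homology of the Tits building to its local homology at $W$ gives a map $\St(X)\to\St(W)\otimes\St(X/W)$. With Koszul signs, the sum of these maps is
\[
[v_1,\dots,v_n]\longmapsto\sum_{I\subset[n]}\pm[v_a:a\in I]\otimes[\bar v_a:a\notin I].
\]
This formula is coassociative and multiplicative; compare \cite{AMP,KRS}. Let $Q=LU$ be the standard parabolic subgroup of type $(a,b)$. Shapiro's lemma and the projection $Q\to L$ give maps
\begin{align*}
\cH(V)&\to\rH_*\bigl(Q(\Z);\St_a\otimes\St_b\otimes\C[\Iso(R^n,V)]\bigr)\\
&\to\rH_*\bigl(L(\Z);\St_a\otimes\St_b\otimes\C[\Iso(R^n,V)/U(R)]\bigr).
\end{align*}
By the K\"unneth formula, the target is the part of $(\cH\circ\cH)(V)$ indexed by summands of rank $a$. This defines $\Delta$. On groupoids, the second map is induced by $(W\subset X)\mapsto(W,X/W)$. This functor commutes with direct sums and with refinement of flags, so the identities for $\St$ pass to $\cH$. Thus $\cH$ is a Hopf monoid.

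\subsection{Automorphic forms}
Let $\nu=|\det|$, and let $\times$ denote normalized parabolic induction. A cuspidal representation means a cuspidal automorphic representation of some $\GL_d(\mathbb A_\Q)$, not necessarily unitary. It is a {\bf character} if $d=1$ and {\bf large} if $d\ge2$. Its {\bf parameters} are the $d$ coordinates of its infinitesimal character.

A {\bf support} is a finite set $\fm$ of cuspidal representations whose parameters, taken together, are distinct real numbers with integer differences. Its {\bf center} $z(\fm)$ is the mean of its parameters. For $\rho\in\fm$, the twist $\rho\nu^{-z(\rho)}$ is unitary, so the parameters of $\rho$ are symmetric about $z(\rho)$.

Let $\cA_\fm$ be the space of automorphic forms with cuspidal support $\fm$. We allow polynomial factors in $\log\nu$, instead of dividing by the split center, and we write $\tilde\pi=\pi\otimes\C[\log\nu]$. For each ordering $w=(\rho_1,\dots,\rho_r)$ of $\fm$, the constant term has a component
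\[
\ct_w\colon\cA_\fm\to\tilde\rho_1\times\dots\times\tilde\rho_r.
\]
A form killed by every $\ct_w$ is zero.

A {\bf link} is a pair $\{\rho,\rho\nu\}\subset\fm$. A set $E$ of links partitions $\fm$ into its connected components. These are {\bf segments}, that is, sets $\sigma=\{\rho,\rho\nu,\dots,\rho\nu^{t-1}\}$.

Let $\cB$ be a module for $\GL_m$ whose generalized infinitesimal character is that of an irreducible finite-dimensional $\mathfrak{gl}_m$-module $Y$. Put
\[
\codim\cB=\tbinom m2-\max\{q:\rH^q(\mathfrak{gl}_m,\mathrm{SO}_m;\cB\otimes Y^*)\ne0\}.
\]
We use the following known results.

\smallskip
\noindent{\bf (A1)} (M\oe glin--Waldspurger \cite{MW}.) Up to twist, the discrete spectrum consists of one representation $\delta(\sigma)$ for each segment $\sigma$. Its only nonzero cuspidal constant term embeds it in $\rho\times\rho\nu\times\dots\times\rho\nu^{t-1}$.

\smallskip
\noindent{\bf (A2)} (Franke \cite[Theorem 14]{Fr}.) For each $E$, order its segments so that $z(\sigma_1)\ge\dots\ge z(\sigma_k)$, and put $I_E=\tilde\delta(\sigma_1)\times\dots\times\tilde\delta(\sigma_k)$. Define a linear map $\Eis_E\colon I_E\to\cA_\fm$ as follows. Twist by a spectral parameter $\lambda$, form the Eisenstein series, and take its constant Laurent coefficient at $\lambda=0$ along a generic line. Then the images of the maps $\Eis_E$ span $\cA_\fm$.

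\smallskip
\noindent{\bf (A3)} (Franke \cite[Theorem 18]{Fr}, Franke--Schwermer \cite{FS}.) Put $M=\det^{n-1}\otimes\C[\GL_n(R)]$. Let $h^*(\cB)$ be the space of level $N$ vectors in $\rH^*(\mathfrak{gl}_n,\mathrm O_n;\cB\otimes\mathrm{sgn}^{n-1})$. For a standard parabolic subgroup $Q$, possibly $\GL_n$ itself,
\[
\rH^*(Q(\Z);M)=\bigoplus h^*(\cA_{\fm_1}\times\dots\times\cA_{\fm_s}).
\]
The sum runs over the supports $\fm$ with parameters $\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2$ and over their ordered partitions of type $Q$. Restriction to a smaller parabolic subgroup is induced by the constant term. The comparison holds for all levels and both signs. By the Borel--Serre bound on the cohomological dimension, it follows that $\codim\cA_\fm\ge0$ whenever the parameters of $\fm$ are consecutive.

\smallskip
\noindent{\bf (A4)} (Shapiro's lemma and Kostant's theorem \cite[III.3]{BW}.) An {\bf inversion} of $\cB_1\times\dots\times\cB_s$ is a pair of parameters in which the smaller one belongs to an earlier factor. If there are $\iota$ inversions, then the cohomology of this module comes from the cohomology of the unipotent radical $U$ in degree $\dim U-\iota$, and
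\[
\codim(\cB_1\times\dots\times\cB_s)\ge\iota+\sum_a\codim\cB_a.
\]

\smallskip
\noindent{\bf (A5)} (Speh \cite{Sp}, Vogan--Zuckerman \cite{VZ}.) Let $\sigma$ be a segment of $t$ representations of rank $d\ge2$. Put $m=dt$, and let $\epsilon\in\{0,1\}$ be the parity of $d$. Up to twist, $\delta(\sigma)_\infty$ is cohomologically induced from $\GL_t(\C)^{\lfloor d/2\rfloor}\times\GL_t(\mathbb R)^\epsilon$. Its $(\mathfrak{sl}_m,\mathrm{SO}_m)$-cohomology lies in degrees from $r$ to $\binom{m+1}2-1-r$, where $4r=m(m+1-t)-\epsilon t$.

\smallskip
In (A5) we have $4r\ge m(m/2+1)$ for $d$ even, and $4r\ge\frac23m(m+1)$ for $d$ odd. In both cases $4r\ge5m-8$. Hence
\begin{equation}\label{eq:large}
\codim\tilde\delta(\sigma)\ge r-(m-1)\ge m/4-1.
\end{equation}

Let $\cA_\fm^E$ be the submodule of forms $f$ such that $\ct_wf=0$ whenever $w$ places $\rho\nu$ before $\rho$ for some link $\{\rho,\rho\nu\}\in E$.

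\begin{lemma}\label{lem:basis}
For every set of links $E_0$, we have $\cA_\fm^{E_0}=\bigoplus_{E\supset E_0}\Eis_E(I_E)$ as vector spaces. The constant term induces an isomorphism of modules
\[
\cA^E_\fm\Big/\sum_{E'\supsetneq E}\cA_\fm^{E'}\cong I_E.
\]
\end{lemma}

\begin{proof}
Let $w(E)$ list the segments of $E$ as in (A2), each in increasing order. By (A1), the constant term formula for an Eisenstein series induced from $I_E$ has one term for each shuffle of the segments. The members of $\fm$ are distinct, so different shuffles give different orderings. Hence $\Eis_E(I_E)\subset\cA_\fm^E$, and $\ct_{w(E)}\Eis_E$ is the natural embedding of $I_E$.

If a link $\{\rho,\rho\nu\}$ is not in $E$, then the segment containing $\rho\nu$ has the larger center. So $\ct_{w(E)}$ kills $\cA_\fm^{E'}$ unless $E'\subset E$. By (A2), any form can be written as $f=\sum\Eis_E(x_E)$. If $E$ is minimal with $x_E\ne0$, then $\ct_{w(E)}f=x_E$. This shows that the sum is direct. It also shows that $f\in\cA_\fm^{E_0}$ forces $E\supset E_0$ whenever $x_E\neq0$. The isomorphism is given by $\ct_{w(E)}$.
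\end{proof}

We say that two segments {\bf commute} if no link joins them and the standard intertwining operator $\delta(\sigma)\times\delta(\sigma')\to\delta(\sigma')\times\delta(\sigma)$ is holomorphic and invertible at $\lambda=0$. Segments with equal centers commute, because intertwining operators are unitary on the unitary axis.

\begin{lemma}\label{lem:factor}
Let $(\fm_1,\dots,\fm_s)$ be an ordered partition of $\fm$. Let $C$ be the set of links joining different parts, and let $E_0$ be a set of links disjoint from $C$. Assume:
\begin{itemize}
\item[$(*)$] If $E\supset E_0$ is disjoint from $C$, and $\sigma\subset\fm_a$ and $\sigma'\subset\fm_b$ are segments of $E$ with $a<b$, then either $z(\sigma)\ge z(\sigma')$ or $\sigma$ and $\sigma'$ commute.
\end{itemize}
Then the constant term induces an isomorphism
\[
\cA_\fm^{E_0}\Big/\sum_{\ell\in C}\cA_\fm^{E_0\cup\{\ell\}}\;\cong\;\cA_{\fm_1}^{E_0}\times\dots\times\cA_{\fm_s}^{E_0}.
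\]
\end{lemma}

\begin{proof}
If $\ell=\{\rho,\rho\nu\}\in C$, then $(*)$ shows that $\rho\nu$ lies in the earlier part. So this component of the constant term kills $\cA_\fm^{\{\ell\}}$, and the map is defined. For $E$ as in $(*)$, it sends $\cA_\fm^E$ into $\cA_{\fm_1}^E\times\dots\times\cA_{\fm_s}^E$.

By Lemma~\ref{lem:basis}, these submodules filter the two sides. The graded pieces are $I_E$ on the left, and the product of the same factors in another order on the right. The map between them is given by the standard intertwining operator and its derivatives in $\lambda$. That operator is a composite of exchanges of commuting segments, so it is holomorphic and invertible at $\lambda=0$. The map on graded pieces is triangular with respect to the degree in the logarithms. It is therefore bijective.
\end{proof}

Let $\fm$ have total rank $n$. A {\bf cut} of $\fm$ is a number $0<a<n$ such that each member of $\fm$ has either all or none of its parameters among the $a$ largest. A set $c$ of cuts divides $\fm$ into parts $\fm_1,\dots,\fm_s$, listed with decreasing parameters. Put
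\[
\cA_{\fm,c}=\cA_{\fm_1}\times\dots\times\cA_{\fm_s}.
\]
By Lemma~\ref{lem:factor}, this is the quotient of $\cA_\fm$ that retains $I_E$ exactly when no link of $E$ crosses a cut in $c$. For a set $c_0$ of cuts, the constant term maps form a complex
\begin{equation}\label{eq:cuts}
\cA_\fm\to\bigoplus_{c\subset c_0,\ |c|=1}\cA_{\fm,c}\to\bigoplus_{c\subset c_0,\ |c|=2}\cA_{\fm,c}\to\cdots.
\end{equation}
As a complex of vector spaces, it is a sum of the $I_E$ tensored with augmented cochain complexes of simplices. So it is exact except at the first term. There the kernel is the sum of the $\Eis_E(I_E)$ for which $E$ crosses every cut in $c_0$.

For example, let $\tau$ be a segment of characters and let $E_0$ be a set of its links. Taking $c_0$ to be the cuts crossed by $E_0$, we get a resolution of $\cA_\tau^{E_0}$ of length $|E_0|$. By (A3) and (A4),
\begin{equation}\label{eq:run}
\codim\cA_\tau^{E_0}\ge-|E_0|.
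\end{equation}

\subsection{Supports without cuts}
The delicate case is a long segment of characters lying between the two parameters of a cusp form on $\GL_2$. The following lemma handles it.

\begin{lemma}\label{lem:commute}
Let $\rho\in\fm$ have rank two. Let $\sigma\subset\fm$ be a segment of characters whose parameters lie between those of $\rho$. Call a character $\eta$ {\bf near} if $|z(\eta)-z(\rho)|<2$. If the near characters of $\sigma$ form an empty set or a segment with center $z(\rho)$, then $\sigma$ and $\rho$ commute.
\end{lemma}

\begin{proof}
Let $\sigma_0$ be the set of near characters. By (A1), $\delta(\sigma)$ embeds in a product of $\delta(\sigma_0)$ and single characters that are not near. The intertwining operators in both directions are restrictions of composites of those for the factors. The segment $\sigma_0$ commutes with $\rho$, because the centers agree. It remains to treat one character $\eta$ with $s=|z(\eta)-z(\rho)|\ge2$.

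Put the factor with the larger center first. Since $s>3/2$, the intertwining integral on $\GL_3$ converges absolutely. It is therefore holomorphic, and it is a convergent product of nonzero local operators. We claim that each $\eta_v\times\rho_v$ is irreducible.

At a finite place, the exponents in the supercuspidal support of $\rho_v$ are within $1/2$ of $z(\rho)$. None of them differs from $z(\eta)$ by $1$, so irreducibility follows from \cite{Ze}. At infinity, $\rho_\infty$ is a twisted discrete series with parameters $z(\rho)\pm\kappa$, and $s<\kappa$. By Speh's criterion \cite{Mo}, reducibility would require $s-\kappa$ to be a positive integer. This proves the claim.

So the operator is invertible. By the functional equation, its inverse is the operator in the other direction.
\end{proof}

\begin{proposition}\label{prop:nocut}
If $\fm$ has $n\ge2$ consecutive parameters and no cut, then $\codim\cA_\fm\ge n/4-1$.
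\end{proposition}

\begin{proof}
A {\bf run} is a maximal segment of characters in $\fm$. Given a run and a large $\rho\in\fm$, let $a_\rho$ and $b_\rho$ be the numbers of parameters of $\rho$ above and below the run. Linked representations have the same numbers. The {\bf depth} of the run is $u=\sum_\rho\min(a_\rho,b_\rho)$. Since there is no cut, $u\ge1$.

Suppose that $u=1$ and that the center of a segment of large representations lies in the interval spanned by the run. This segment has parameters on both sides of the run, so it consists of a single $\rho$. By symmetry $a_\rho=b_\rho$, so $\rho$ has rank two. In this case we call the run {\bf critical}. It has at most four characters near $\rho$.

Let $Z$ be the set consisting of:
\begin{itemize}
\item all links between large representations;
\item all links in runs of depth at least two;
\item the links between near characters in each critical run.
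\end{itemize}
By Lemma~\ref{lem:basis}, $\cA_\fm$ has a filtration with one quotient
\[
\cB=\cA_\fm^{E_0}\Big/\sum_{\ell\in Z\setminus E_0}\cA_\fm^{E_0\cup\{\ell\}}
\]
for each $E_0\subset Z$. It suffices to bound $\codim\cB$. Delete the links in $C=Z\setminus E_0$, and let the parts $\fm_a$ be the components of the remaining links, ordered by decreasing center.

We check $(*)$. It holds for two parts made of characters, since they span disjoint intervals. It also holds for two parts whose links all lie in $E_0$. This leaves a part $\tau$ of a run of depth one and a part made of large representations. If the center of the latter is outside the interval spanned by $\tau$, there is nothing to check. Otherwise the run is critical and the large part is $\{\rho\}$. The near characters of $\tau$ then form a nonempty set $\tau_0$, which lies in one segment of every $E\supset E_0$. There are three cases.
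\begin{itemize}
\item If $\tau=\tau_0$, then all links of $\tau$ lie in $E_0$.
\item If $\tau$ extends beyond $\tau_0$ only downwards, then $\tau$ comes after $\rho$, and each of its segments has center at most $z(\rho)$. The upward case is symmetric.
\item If $\tau$ extends both ways, then $\tau_0$ has center $z(\rho)$. Each segment of $\tau$ commutes with $\rho$ by Lemma~\ref{lem:commute}.
\end{itemize}
Thus Lemma~\ref{lem:factor} gives $\cB\cong\cA_{\fm_1}^{E_0}\times\dots\times\cA_{\fm_s}^{E_0}$, and we can apply (A4).

Consider a run of length $m$ and depth $u$. It has at least $um$ inversions with large parts. By \eqref{eq:run}, its own parts contribute at least $-(m-1)$ if $u\ge2$, and at least $-\min(3,m-1)$ if $u=1$. In both cases the net contribution is at least $m/4$.

Suppose there are $k$ large parts. As $\fm$ has no cut, the intervals spanned by their parameters have connected union. Two parts whose intervals meet have an inversion in either order. So there are at least $k-1$ inversions between large parts. By \eqref{eq:large}, a large part of rank $m$ contributes at least $m/4-1$. Adding everything gives $\codim\cB\ge n/4-k+(k-1)$.
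\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:prim}]
Let $n\ge2$. For $c\subset\{1,\dots,n-1\}$, let $Q_c=L_cU_c$ be the standard parabolic subgroup of type $c$. The cobar complex of $\cH$ in rank $n$ has one term $\cH_c$ for each $c$, indexed by the flags of type $c$.

Borel--Serre duality for $L_c$ and Poincar\'e duality for $U_c(\Z)$ identify the weight $j$ part of $\cH_c$ with the quotient of $\rH^{\binom n2-j}(Q_c(\Z);M)$ that comes from the top cohomology of $U_c(\Z)$. Under these identifications, with suitable orientations, the coproduct becomes restriction. Indeed, the dualizing modules are the compactly supported cohomology groups of the closed faces of the Borel--Serre bordification. Restriction to a face is Lefschetz dual to a boundary map. That boundary map is the map to local homology of the building that we used to define $\Delta$.

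By (A3) and (A4), the top cohomology of $U_c$ corresponds to the ordered partitions without inversions. Therefore
\[
\cH_c=\bigoplus_{\fm}h^*(\cA_{\fm,c}),
\]
summed over the $\fm$ for which $c$ consists of cuts. So the cobar complex is the sum over $\fm$ of the first pages of the hypercohomology spectral sequences of \eqref{eq:cuts}, with $c_0$ the set of all cuts of $\fm$. By Theorem~\ref{thm:degenerate}(b), the $\natural$-part of the second page lies in the first column. It follows that
\[
\Prim(\cH)_j^\natural(R^n)=\bigoplus_\fm h^{\binom n2-j}(\cA_\fm')^\natural,
\]
where $\cA'_\fm$ is the kernel of the first map in \eqref{eq:cuts}.

Suppose that $\fm$ has a cut and $\cA'_\fm\ne0$. Then every cut is crossed by a link. If $\{\rho,\rho\nu\}$ crosses a cut, then all parameters of $\rho\nu$ exceed all those of $\rho$, so $\rho$ is a character. The positions next to such a cut are then cuts as well, or ends. Hence $\fm$ is a single segment of characters, and $\cA'_\fm=\tilde\delta(\fm)$. Since $\delta(\fm)$ is a character of the determinant, its cohomology has no $\natural$-part.

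So only supports without cuts contribute. For these $\cA_\fm'=\cA_\fm$, and Proposition~\ref{prop:nocut} gives $j\ge n/4-1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gen}]
Extension of scalars lets us take $\bk=\C$. Induction from $\GL_n^\pm(R)$ to $\GL_n(R)$ is exact, faithful and symmetric monoidal. It takes $\rH_j(\Gamma(N);\St)$ to $\cH_j$, and it takes $\bA_{\Gamma(N)}$ to $A=\Sym\cH_0(1)$. So it suffices to bound $\Tor_i^A(\C,\cH_j)$.

The space $\cH_0(1)$ has odd parity and is the sum of the even characters of $R^\times$. The map $A\to\cH_0$ is onto, because integral apartment classes generate $\St_n$ \cite{AR}. The space $\cH_j^\inv(R^n)$ is a quotient of a sum of copies of $\rH_j(\SL_n(\Z);\St_n\otimes\C)$. It vanishes for $n\ge j+2$ by Theorem~\ref{thm:deng}. Together with Theorem~\ref{thm:prim}, this verifies the hypotheses of Theorem~\ref{thm:alg} when $N$ is prime. Theorem~\ref{thm:main} follows.

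For general $N$, apply Theorem~\ref{thm:degenerate} to $\cH$. The indecomposables of the monoid $\cH$ are contained in $P$. By the bounds just given, $P_j$ lies in ranks at most $4j+4$, which is at most $8j$ when $j\ge1$. As a module over $\cH_0$, the space $\cH_j$ is generated by products of indecomposables whose weights are positive and add up to $j$. Such a product has rank at most $8j$. Since $A\to\cH_0$ is onto, Theorem~\ref{thm:gen} follows.
\end{proof}

\section{Codimension one at level three}\label{sec:three}

In this section we prove Theorem~\ref{thm:three}, with coefficients in any nonzero commutative ring $\bk$. Let $\bA$ and $\St$ be the apartment and Steinberg monoids of $\Z$, and let $I$ be the kernel of the surjection $\bA\to\St$. Let $\bar\bA$, $\overline\St$ and $\bar I$ be the corresponding objects for $\F_3$. Write $\Gamma=\Gamma(3)$. We use the following facts from \cite[\S\S2--5]{MNP}.
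\begin{itemize}
\item The ideals $I$ and $\bar I$ are generated in rank two by the relations $[v,v']=[v,v-v']+[v-v',v']$. For $\Z$ this is Bykovski\u\i's theorem \cite{By}.
\item Each $\bA(\Z^n)$ is a free $\bk[\Gamma_n(3)]$-module. Taking $\Gamma$-coinvariants turns $\bA\to\St$ into $\bar\bA\to\overline\St$.
\item The groups $\Tor_*(\bk,M)$ over an apartment monoid are computed by a Koszul complex $K(M)$. Its degree $i$ term at $X$ is the sum of the $M(C)$ over the splittings of $X$ into $i$ unordered lines and a summand $C$.
\end{itemize}
The proof in \cite{MNP} bounds the ranks of the second syzygies of $\overline\St$. We show instead that all of these syzygies lift to $\Z$.

\begin{proposition}\label{prop:lift}
For every lattice $X$, the map $\Tor_2^{\bA}(\bk,\St)(X)\to\Tor_2^{\bar\bA}(\bk,\overline\St)(X/3X)$ is onto.
\end{proposition}

\begin{proof}
We may assume $X\ne0$. Fix a surjection $F\colon X\to\Z$. For a summand $C$, let $\St'(C)\subset\St(C)$ be spanned by the bases on which $|F|\le1$. If $F|_C=0$, then $\St'(C)=\St(C)$. Otherwise we claim that
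\[
\St'(C)=\bigoplus_{v\in C,\ F(v)=1}[v]\cdot\St(C\cap\ker F).
\]
The relation above lowers the number of basis vectors with $F=1$ until only one is left, so the right side spans. The sum is direct because the coproduct $\St(C)\to\St(C/\Z v)$ is an isomorphism on the summand of $v$ and kills the others.

Let $K'\subset K(\St)(X)$ be the subcomplex formed from $\St'$ and the lines whose generators have $|F|\le1$. The same description applies over $\F_3$, where the corresponding subcomplex is all of $K(\overline\St)(X/3X)$. We compare the two.

Filter $K'$ by the number $m\ge1$ of vectors with $F=1$, counting both the Koszul lines and the vector $v$. The $m$th graded piece is $K(\St)\otimes L_m$, where the first factor is evaluated on summands of $\ker F$. Here $L_m$ is a two-term complex in rank $m$. In degree $m$ it is free on the unordered bases contained in $F^{-1}(1)$. In degree $m-1$ it is free on such bases with one distinguished vector. Its differential is a sum of diagonal maps $\bk\to\bk^m$. So its homology is a free module $L'_m$ in degree $m-1$, and $L_1'=0$.

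Now $\Tor_0^\bA(\bk,\St)=\bk$, and $\Tor_1^\bA(\bk,\St)$ is the rank two part $I_2$ of $I$. Hence the first page of the spectral sequence is $L_2'$ in total degree one, and
\[
L_3'\oplus(I_2\otimes L_2')
\]
in total degree two. The former lies in rank two and the latter in ranks three and four. So no differential leaves total degree two.

The same holds over $\F_3$. The map of first pages is onto in total degree two. Indeed, $I_2\to\bar I_2$ is onto, and the stabilizer of $F$ in $\GL(X)$ maps onto its stabilizer in $\GL(X/3X)$. Therefore the map on second homology is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Put $M=\rH_1(\Gamma;\St)$. The facts recalled above give an exact sequence of $\bar\bA$-modules $0\to M\to I_\Gamma\to\bar I\to0$. Hence we have an exact sequence
\[
\Tor_1^{\bar\bA}(\bk,I_\Gamma)\to\Tor_1^{\bar\bA}(\bk,\bar I)\to\Tor_0^{\bar\bA}(\bk,M)\to\Tor_0^{\bar\bA}(\bk,I_\Gamma).
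\]
The surjection of Proposition~\ref{prop:lift} is the map $\Tor_1^\bA(\bk,I)\to\Tor_1^{\bar\bA}(\bk,\bar I)$, which factors through the first arrow. So the first arrow is onto and the last is injective. Since $I_\Gamma$ is generated in rank two, so is $M$. Finally, Borel--Serre duality identifies the rank two part of $M$ with $\rH^0(\Gamma_2(3);\bk)=\bk$, and $M$ vanishes in lower ranks.
\end{proof}

\end{document}
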